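\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LS}{\leqslant}
\newcommand{\GS}{\geqslant}
\newcommand{\EPS}{\varepsilon}
\newcommand{\LOC}{\mathrm{loc}}
\newcommand{\TAIL}[1]{[\![#1]\!]}
\DeclareMathOperator*{\ESUP}{ess\,sup}
\DeclareMathOperator*{\OSC}{ess\,osc}
\DeclareMathOperator{\CURL}{curl}
\DeclareMathOperator{\RE}{Re}
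\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\title[Minimal defect for the Saffman--Taylor problem]
{Minimal defect and global weak solutions for the Saffman--Taylor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two incompressible fluids of different viscosities in a
two-dimensional porous medium, without surface tension. Relaxed solutions are
quasi-ordered by comparing, at almost all times, how far the fluids are from
being separated. We prove that minimal elements exist and that their defect
vanishes. This gives a global weak solution for every measurable initial
configuration, every viscosity ratio different from one, and arbitrary densities
and flow rate. There are infinitely many solutions whenever the initial
configuration violates the Saffman--Taylor stability condition.
\end{abstract}

\maketitle

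%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The Saffman--Taylor (or Muskat) problem
\begin{equation}
  \left.\begin{array}{r}
    \partial_t s+\nabla\cdot(sv)=0,\qquad \nabla\cdot v=0
\\[1ex]
    \mu(s)v+\nabla p+\varrho(s)e_2=0
  \end{array}\right\}
  \quad\text{in $(0,\infty)\times\Omega$}
\label{E:ST}
\end{equation}
describes two incompressible fluids in a porous medium or a Hele-Shaw cell; see
\cite{Muskat,SaffmanTaylor}. We work in the periodic channel
$\Omega:=\T\times\R$, with $\T:=\R/\mathbb{Z}$. The unknown $s\in\{0,1\}$ is the
indicator function of the first fluid, $v$ is the velocity, and $p$ is the
pressure. Viscosity and density are given by
\[
  \mu(s):=s\mu_1+(1-s)\mu_2,
  \qquad
  \varrho(s):=s\varrho_1+(1-s)\varrho_2 .
\]
We assume that the viscosities are different, and label the fluids so that
$\mu_1>\mu_2>0$. We prescribe initial data $s_0$ and the flow rate
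$\int_\T v^2\,dx_1=U\in\R$. Components of vector fields are indicated by
superscripts.

\begin{definition}[Weak Solutions]\label{D:WEAK}
A \emph{weak solution} of \eqref{E:ST} is a pair of measurable maps
$s\colon(0,\infty)\times\Omega\to\{0,1\}$ and
$v\colon(0,\infty)\times\Omega\to\R^2$ with
\begin{equation}
  \ESUP_{t>0}\ \sup_{n\in\mathbb{Z}}\int_{\T\times(n,n+1)}|v(t,x)|^2\,dx<\infty,
\label{E:ULOC}
\end{equation}
such that the following holds. The first equation in \eqref{E:ST} is satisfied in
the sense of distributions, with initial data $s_0$. For a.e.\ $t$ the velocity
is divergence-free, has flow rate $U$, and satisfies Darcy's law (the last
equation in \eqref{E:ST}) for some $p\in H^1_\LOC(\Omega)$.
\end{definition}

The map $t\mapsto s(t)$ then has a weak* continuous representative. If $s_0$
takes values in $\{0,1\}$, it follows that $s(t)\to s_0$ strongly in
$L^1_\LOC(\Omega)$ as $t\to0$.

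Let $U_*:=-(\varrho_1-\varrho_2)/(\mu_1-\mu_2)$ be the critical speed. The
stability condition of Saffman and Taylor can be written as
\begin{equation}
  \nabla\cdot\big(\mu(s)(v-U_*e_2)\big)\LS0 .
\label{E:STABLE}
\end{equation}
It says that, in the frame moving with velocity $U_*e_2$, the less viscous fluid
nowhere advances into the more viscous one. Regular, strictly stable interfaces
have a classical evolution for a short time \cite{CCG}, and for all time under
size restrictions \cite{SCH,GGPS}. In the unstable regime the interface problem
is ill-posed \cite{SCH}, and one observes viscous fingering. Otto \cite{Otto}
proposed to describe this regime by a relaxation, in which $s\in[0,1]$ is a
volume fraction.

Weak solutions in the unstable regime have been obtained by convex integration,
following De Lellis and Sz\'ekelyhidi \cite{DLS}. For equal viscosities see
\cite{CFG,Sz,CCF,FS,CFM,CFGe}. In that case the velocity is a singular integral
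of $s$. For different viscosities it depends non-linearly on $s$, through an
elliptic equation with discontinuous coefficients, and much less is known.
Mengual \cite{Mengual} computed the relaxation and treated the flat interface.
Luna-Velasco and Mengual \cite{LVM} recently constructed mixing solutions in the
plane, for a short time, starting from regular interfaces in the fully unstable
regime. To our knowledge, it has been open whether \eqref{E:ST} with a viscosity
jump has global weak solutions for general initial data, even for smooth
interfaces. We will show that it does. For the incompressible Euler equations, a
result of this kind was recently proved in \cite{DW}, by an argument that uses
the convexity of the relaxation. The relaxation of \eqref{E:ST} is not convex.

\subsection*{Relaxed solutions}

The quantity $\mu(s)U_*+\varrho(s)$ does not depend on $s$. For $u:=v-U_*e_2$,
Darcy's law therefore says that $\mu(s)u$ is a gradient. If $U=U_*$, then the
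translation of $s_0$ with velocity $U_*e_2$ solves \eqref{E:ST}. Otherwise we
pass to the moving frame, rescale time, and reflect $x_2$ if necessary. This
reduces the problem to
\begin{equation}
  \varrho_1=\varrho_2=0,\qquad U=1,\qquad \mu_2=1,\qquad \mu_1=M>1 .
\label{E:NORMAL}
\end{equation}

In a mixture the fluids have mean velocities $u_1,u_2$ and fluxes $q_1=su_1$,
$q_2=(1-s)u_2$. The total velocity and the negative pressure gradient are
\[
  u:=q_1+q_2,\qquad g:=Mq_1+q_2 .
\]
The state $Z:=(s,q_1,q_2)$ satisfies the linear system
\begin{equation}
\begin{gathered}
  \partial_ts+\nabla\cdot q_1=0,\qquad \nabla\cdot u=0,\qquad \CURL g=0,
\\
  \int_\T u^2\,dx_1=1,\qquad \int_\T g^1\,dx_1=0 .
\end{gathered}
\label{E:LIN}
\end{equation}
In these variables the relaxed constraint (compare \cite{Mengual}) is given by
the open set
\[
  \U:=\Big\{\big(s,su_1,(1-s)u_2\big)\colon
    0<s<1,\ (u_2-u_1)\cdot(u_2-Mu_1)<0\Big\}.
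\]
Thus $u_2$ lies in the open disc with diameter $[u_1,Mu_1]$. This implies
$|u|\GS|u_1|$ and $|u_2|\LS M|u_1|$. We also have the identity
\[
  u\cdot g=sM|u_1|^2+(1-s)|u_2|^2-s(1-s)\,(u_2-u_1)\cdot(u_2-Mu_1).
\]
Hence all states in the closure $\overline\U$ satisfy
\begin{equation}
  |q_1|\LS s|u|,\qquad |q_2|\LS M(1-s)|u|,\qquad |q_1|^2+|q_2|^2\LS u\cdot g .
\label{E:HULL}
\end{equation}

\begin{definition}[Relaxed Solutions]
A \emph{relaxed solution} is a map $Z$ with values in $\overline\U$ that solves
\eqref{E:LIN} with initial data $s_0$, and whose fluxes satisfy the bound
\eqref{E:ULOC}. We denote by $S$ the set of relaxed solutions.
\end{definition}

Because of \eqref{E:HULL}, the relaxed solutions with $s\in\{0,1\}$ a.e.\ are
exactly the weak solutions of \eqref{E:ST} with parameters \eqref{E:NORMAL}.

\subsection*{Partial regularity}

Convex integration requires a relaxed solution with values in $\U$ and some
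continuity on the set where $0<s<1$. Such solutions are usually built from an
ansatz near a given interface. We will instead use the room inside $\U$ to insert
a diffusion. With $N:=(1+M)/2$, we close \eqref{E:LIN} by
\begin{equation}
  q_1=F(s)u+f(s)W,
  \qquad
  F(s):=\frac{s}{s+N(1-s)},\quad f(s):=s(1-s).
\label{E:CLOSURE}
\end{equation}
For $W=0$ this is a fractional flow law of the type used by Koval \cite{Koval},
and it places $u_2$ at the center of the disc. The constraint allows any $W$ for
which $|W|/|u|$ is small pointwise. The diffusive flux must therefore be limited,
as in \cite{Rosenau}, and it must degenerate wherever the flow stagnates.

To deal with stagnation we use the classical fact that potential and stream
function of a planar elliptic equation form a quasiregular map; see
\cite{AIM,AN}. In our setting this map is a homeomorphism. In the coordinates it
defines, we take a saturated fractional diffusion of order close to one. This
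gives compactness, and De Giorgi's method gives continuity at almost every point
of the mixing zone.

\subsection*{Minimal defect}

For the isentropic Euler equations, Westdickenberg \cite{W} proposed to
quasi-order relaxed solutions by a measure of their defect at almost all times.
Following Wallace \cite{Wallace}, he found minimal elements in the intersection
of a chain of closed subsets of a compact set. He asked whether the defect can be
made to vanish, and whether some solution is minimal in comparison with all
others. For \eqref{E:ST}, the analogues of both questions have a
positive answer. For $Z\in S$ let
\[
  D(t|Z):=\int_\Omega f\big(s(t,x)\big)\,e^{-|x_2|}\,dx .
\]

\begin{definition}
For $\tilde Z,Z\in S$ we write $\tilde Z\preccurlyeq Z$ if
$D(t|\tilde Z)\LS D(t|Z)$ for a.e.\ $t$. We call $Z$ \emph{minimal} if
$\tilde Z\preccurlyeq Z$ implies $Z\preccurlyeq\tilde Z$.
\end{definition}

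\begin{theorem}\label{T:MAIN}
Let $M>1$ and let $s_0\colon\Omega\to[0,1]$ be measurable. Then $S$ has a minimal
element, and $Z\in S$ is minimal if and only if $D(t|Z)=0$ for a.e.\ $t$.

Consequently, for all $\mu_1>\mu_2>0$, all $\varrho_1,\varrho_2,U\in\R$, and all
measurable $s_0\colon\Omega\to\{0,1\}$, the problem \eqref{E:ST} has a global
weak solution.
\end{theorem}

\begin{theorem}\label{T:MANY}
Suppose that $s_0\colon\Omega\to\{0,1\}$ and its Darcy velocity $v_0$ (see
Remark~\ref{R:DARCY}) do not satisfy \eqref{E:STABLE} in the sense of
distributions. Then for every $t_*>0$ there are infinitely many global weak
solutions whose restrictions to $(0,t_*)$ are distinct.
\end{theorem}

Both theorems are proved in Section~\ref{S:MD}.

\begin{remark}
In \cite{W} the set of relaxed solutions is compact and the sets of predecessors
are closed. Here the constraint is not convex, and the defect is only upper
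semicontinuous under weak convergence. We use a Baire-type argument inside a
smaller compact set, in which the defect can always be lowered. Most of the paper
is devoted to constructing the relaxed solution that generates this set.
\end{remark}

\begin{remark}
Unlike the constructions in \cite{CCF,FS,LVM}, ours does not describe the shape
of the mixing zone. We do not claim that the velocity is bounded, or that $s(t)$
is an indicator function for every $t$ rather than almost every $t$. The proof is
restricted to two space dimensions.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasiconformal Maps}

We identify $\R^2$ with $\mathbb{C}$, so that $\xi^\perp=i\xi$. Functions on
$\Omega$ are regarded as periodic functions on $\R^2$. Positive constants $c,C$
depend only on $M$; further dependencies are indicated by subscripts.

A map $\Phi\in H^1_\LOC(O;\R^2)$ on a domain $O\subset\R^2$ is
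\emph{$K$-quasiregular} if $\|D\Phi\|^2\LS K\det D\Phi$ a.e. It is
\emph{$K$-quasiconformal} if it is also a homeomorphism. We use the following
known facts; see \cite{Astala} and Chapters 3, 5, and 13 of \cite{AIM}.

\begin{theorem}\label{T:QC}
\leavevmode
\begin{enumerate}
\item Non-constant quasiregular maps are continuous, open, discrete, and
orientation preserving. In particular, a proper quasiregular map of $\R^2$ of
degree one is quasiconformal.
\item If $\Phi$ is $K$-quasiconformal, then so is $\Phi^{-1}$. We have
$\det D\Phi>0$ a.e., and the change of variables formula holds. Composition with
$\Phi$ preserves $H^1_\LOC$, obeys the chain rule, and changes Dirichlet
integrals by at most a factor $K$.
\item If $\Phi\colon\R^2\to\R^2$ is $K$-quasiconformal and
$\lambda:=|x-x'|/|x-x''|$, then
\[
  |\Phi(x)-\Phi(x')|\LS C_K\max\{\lambda^K,\lambda^{1/K}\}\,|\Phi(x)-\Phi(x'')| .
\]
The set $\NN$ of such maps with $\Phi(0)=0$ and $|\Phi(e_1)|=1$ is compact under
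locally uniform convergence of the maps and their inverses.
\item If $\Phi$ is $K$-quasiregular on $B_{2r}$ and $2\LS m<2K/(K-1)$, then
\[
  \|D\Phi\|_{L^m(B_r)}\LS C_{K,m}\,r^{2/m-1}\|D\Phi\|_{L^2(B_{2r})} .
\]
\end{enumerate}
\end{theorem}

Let $\G:=\{\gamma\in\mathbb{C}\colon\RE\gamma\GS1/2,\ |\gamma|\LS2M\}$. Suppose
that $\Phi=(P,\psi)\in H^1_\LOC$ solves
\begin{equation}
  (\nabla P)^\perp=\gamma\nabla\psi,
  \quad\text{with $\gamma\colon\R^2\to\G$ measurable.}
\label{E:BELT}
\end{equation}
Then $\det D\Phi=\RE\gamma\,|\nabla\psi|^2$, so $\Phi$ is $K$-quasiregular with
$K:=2(1+4M^2)$. We fix this $K$, and we fix exponents depending only on $M$ with
\begin{equation}
\begin{gathered}
  2<p_0<\frac{2K}{K-1},\qquad \alpha:=1-\frac2{p_0},
\\
  0<b\LS\frac18,\qquad 1-\frac{1+2b}{p_0}\GS\frac12+2b .
\end{gathered}
\label{E:EXPO}
\end{equation}

Given a quasiconformal map $\Phi$ of the plane, we use $y=\Phi(x)$ as a second
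coordinate, and we denote a function by the same symbol in both coordinates. Thus
$dy=\det D\Phi\,dx$. By Theorem~\ref{T:QC}, the three quantities
\begin{equation}
  |\Phi(x+re_1)-\Phi(x)|^2,\qquad |\Phi(B_r(x))|,\qquad
  \int_{B_r(x)}|D\Phi|^2
\label{E:COMP}
\end{equation}
are comparable. For $\Phi\in\NN$ and $x,x'\in B_1$ we have
\begin{equation}
\begin{gathered}
  c|x-x'|^K\LS|y-y'|\LS C|x-x'|^{1/K},
\\
  \|D\Phi\|_{L^{p_0}(B_1)}+\|D\Phi^{-1}\|_{L^{p_0}(\Phi(B_1))}\LS C .
\end{gathered}
\label{E:HOLDER}
\end{equation}
For measurable $0\LS\chi\LS1$, H\"older's inequality then gives
\begin{equation}
  \int_{B_1}\chi\,dx\LS C\bigg(\int_{\Phi(B_1)}\chi\,dy\bigg)^{\alpha},
  \qquad
  \int_{\Phi(B_1)}\chi\,dy\LS C\bigg(\int_{B_1}\chi\,dx\bigg)^{\alpha}.
\label{E:AINF}
\end{equation}

The exponent $\alpha$ is too small for the De Giorgi iteration below. It improves
for sets outside of which the coefficient is almost constant, and this is what
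allows us to treat large viscosity ratios. The next lemma is a local variant of
the area estimates for maps that are conformal outside a set; compare
\cite{GR,Astala}.

\begin{lemma}\label{L:AREA}
There exists $\delta_0>0$, depending only on $M$, with the following property.
Let $\Phi\in\NN$ solve \eqref{E:BELT}, let $1/4\LS R'<R\LS1$, and let
$A\subset B_R$ be measurable. If $|\gamma-\gamma_0|\LS\delta_0$ a.e.\ in
$B_R\setminus A$ for some constant $\gamma_0\in\G$, then
\[
  |A\cap B_{R'}|\LS C(R-R')^{-C}\,|\Phi(A)|^{7/8}.
\]
\end{lemma}

\begin{proof}
We may assume that $|\Phi(A)|$ is small.

\medskip

\textbf{Step~1.} Let $\gamma^*:=\gamma_0$ on $A$ and $\gamma^*:=\gamma$
elsewhere. By the Lax--Milgram lemma there is $\chi$ with
$\nabla\chi\in L^2(\R^2)$ and
$\nabla\cdot(\gamma^*\nabla\chi)=\nabla\cdot((\gamma-\gamma^*)\nabla\psi)$. Put
$\psi^*:=\psi+\chi$ and define $P^*$ by $(\nabla P^*)^\perp=\gamma^*\nabla\psi^*$.
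Then $\Phi^*:=(P^*,\psi^*)$ is $K$-quasiregular, and
\[
  \|D\Phi^*-D\Phi\|_{L^2(\R^2)}^2\LS C\int_A|\nabla\psi|^2\,dx\LS C|\Phi(A)| .
\]
The difference $\Phi^*-\Phi$ is quasiregular outside $B_1$. By
Theorem~\ref{T:QC}~(4) and Morrey's inequality, its oscillation on large dyadic
annuli is bounded, so it grows at most logarithmically. Since
$|\Phi(x)|\GS c|x|^{1/K}$ for $|x|\GS1$, the map $\Phi^*$ is proper and of degree
one, hence quasiconformal. The estimate above shows that
$|\Phi^*(A)|\LS C|\Phi(A)|$. With \eqref{E:COMP}, it also shows that
$|\Phi^*(e_1)-\Phi^*(0)|$ is comparable to one.

\medskip

\textbf{Step~2.} The map
$\Psi:=(P^*-\IM\gamma_0\,\psi^*,\ \RE\gamma_0\,\psi^*)$ solves an equation of the
form \eqref{E:BELT}, with coefficient $(\gamma^*-i\IM\gamma_0)/\RE\gamma_0$. In
$B_R$ this coefficient is within $2\delta_0$ of one. For small $\delta_0$, the
map $\Psi$ is therefore $K'$-quasiconformal in $B_R$ with $K'<8/7$. The distance
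from $\Psi(B_{R'})$ to $\partial\Psi(B_R)$ is at least $c(R-R')^K$. We cover
$\Psi(B_{R'})$ by balls of comparable radius and apply Theorem~\ref{T:QC}~(4) to
$\Psi^{-1}$ with $m=16$. This gives
\[
  |A\cap B_{R'}|
  \LS\|D\Psi^{-1}\|^2_{L^{16}(\Psi(B_{R'}))}|\Psi(A)|^{7/8}
  \LS C(R-R')^{-C}|\Phi(A)|^{7/8}.
  \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relaxed Solutions}

The construction has two parameters. The exponent $\beta\in(0,b/K]$ will be fixed
in Proposition~\ref{P:REG}, depending only on $M$. The amplitude $\EPS\in(0,1)$
is any number that is small enough in terms of $M$ and $\beta$.

\subsection{Diffusive Flux}

Let $\PP$ be the compact set of all $\Phi=(P,\psi)\in\NN$ with
$\Phi(x+e_1)=\Phi(x)-e_2$ for all $x$. Each $\Phi\in\PP$ defines fields
\[
  g:=\nabla P,\qquad u:=-(\nabla\psi)^\perp
\]
that satisfy the last four conditions in \eqref{E:LIN}. Equation \eqref{E:BELT}
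then reads $g=\gamma u$. Since $\Phi(x_0+\cdot)-\Phi(x_0)\in\NN$ for all $x_0$,
the estimates \eqref{E:HOLDER} and \eqref{E:AINF} hold on every ball of radius
one.

Let $s\colon\Omega\to[0,1]$ be measurable and $\Phi\in\PP$. For $0<|x'-x''|<1$ we
define
\[
  T(x',x''):=\frac{s(x')-s(x'')}{|x'-x''|^{\beta}}
    \min\bigg\{1,\frac{\EPS|x'-x''|^{2\beta}}{|s(x')-s(x'')|}\bigg\},
\]
and we put $T:=0$ otherwise. With $\zeta:=y''-y'$ we have
\begin{equation}
  |T|\LS C\EPS|\zeta|^{\beta/K},
  \qquad\text{and $T=0$ unless $|\zeta|\LS C$.}
\label{E:TBOUND}
\end{equation}

Fix a vector field $E$, supported in $B_4$ and smooth away from $0$ and $1$, whose
divergence is the Dirac measure at $0$ minus the Dirac measure at $1$, and for
which
\[
  |\nabla^jE(z)|\LS C\big(|z|^{-1-j}+|z-1|^{-1-j}\big),\quad j=0,1 .
\]
It is obtained by cutting off the gradient of the Newtonian potential and adding
a smooth correction. We define
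\begin{gather}
  a(y):=\frac12\iint\frac{T}{|\zeta|^3}\,\frac1{\bar\zeta}\,
    E\Big(\frac{y-y'}{\zeta}\Big)\,dy'\,dy'',
  \qquad
  W:=a^1u+a^2g^\perp,
\label{E:AW}\\
  \E(\chi):=\frac12\iint\frac{T}{|\zeta|^3}\big(\chi(y')-\chi(y'')\big)\,dy'\,dy''.
\nonumber
\end{gather}

We will evaluate $\E$ at $\chi=G(s)\varphi^2$, where
$G\colon[0,1]\to[-1,1]$ is continuous and non-decreasing and
$\varphi\in C_c^\infty(\R^2)$ is a function of $x$. With primes indicating the
point of evaluation, we split
\begin{equation}
  T(\chi'-\chi'')=T\big(G(s')-G(s'')\big)(\varphi')^2
    +T\,G(s'')\big((\varphi')^2-(\varphi'')^2\big).
\label{E:SPLIT}
\end{equation}
The first term is non-negative. We have
$\|\nabla_y\varphi^2\|_{L^1(dy)}\LS C_\varphi$. By \eqref{E:TBOUND}, the
contribution of the second term to $\E$ from the region $|\zeta|<\delta$ is
therefore at most $C_{\beta,\varphi}\,\EPS\delta^{\beta/K}$ in absolute value. In
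particular, the value $\E(G(s)\varphi^2)\in(-\infty,\infty]$ is well-defined, and
\begin{equation}
  \E\big(G(s)\varphi^2\big)\GS-C_{\beta,\varphi}\,\EPS .
\label{E:LOWER}
\end{equation}

\begin{lemma}\label{L:FLUX}
Let $\Omega_n:=\T\times(-n,n)$.
\begin{enumerate}
\item The norm of $a$ in $C^{\beta/2K}(\R^2)$, as a function of $y$, is at most
$C_\beta\EPS$.
\item We have $\int W\cdot\nabla\chi\,dx=-\E(\chi)$ for compactly supported
$\chi\in H^1(\R^2)$.
\item If $s_n\to s$ in $L^1_\LOC$ and $\Phi_n\to\Phi$ in $\PP$, then $a_n\to a$
locally uniformly and $\E(G(s)\varphi^2)\LS\liminf_n\E_n(G(s_n)\varphi^2)$.
\item There is $n_0$, depending only on $M$, such that for fixed $s$ and
$\Phi,\Psi\in\PP$
\[
  \|W_\Phi-W_\Psi\|_{L^2(\Omega_n)}
    \LS C_\beta\EPS\,\|D\Phi-D\Psi\|_{L^2(\Omega_{n+n_0})}
  \quad\text{for all $n$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step~1.} Substituting $y'=y-\zeta z$, we find
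\[
  |a|\LS C\EPS\|E\|_{L^1}\int_{|\zeta|\LS C}|\zeta|^{\beta/K-2}\,d\zeta .
\]
The H\"older bound follows in the same way, because
$\|E(\cdot+z)-E\|_{L^1}\LS C|z|^{\beta/2K}$. This proves (1).

The divergence of $y\mapsto\bar\zeta^{-1}E((y-y')/\zeta)$ is the Dirac measure at
$y'$ minus the one at $y''$. Hence $\int a\cdot\nabla_y\chi\,dy=-\E(\chi)$ if
$\chi$ is smooth in $y$, and both sides are continuous on $W^{1,1}(dy)$. Since
$D\Phi\,W=(\det D\Phi)\,a$, statement (2) follows from Theorem~\ref{T:QC}~(2).

In the situation of (3), we have $s_n\circ\Phi_n^{-1}\to s\circ\Phi^{-1}$ locally
in measure. To see this, approximate $s$ by a continuous function and use
\eqref{E:AINF}. Therefore $T_n\to T$ locally in measure, as functions of
$(y',y'')$. Dominated convergence and (1) give the convergence of $a_n$. Fatou's
lemma applies to the first term in \eqref{E:SPLIT}. The contribution of the
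second term converges, since the region $|\zeta|<\delta$ is uniformly negligible.

\medskip

\textbf{Step~2.} To prove (4) we write \eqref{E:AW} in the coordinate $x$, in
which $T$ does not depend on the map. With $z:=(y-y')/\zeta$ we have
$a_\Phi(x)=\frac12\iint Tk_\Phi\,dx'\,dx''$, where
\[
  k_\Phi:=|\zeta|^{-3}\bar\zeta^{-1}E(z)\det D\Phi(x')\det D\Phi(x'').
\]
Let $\hat k_\Phi$ be the modulus of the same expression, with $E$ replaced by the
integrable function $\hat E(z):=(|z|^{-1}+|z-1|^{-1})\mathbf{1}_{B_8}(z)$. Put
$V:=\Psi-\Phi$ and
\[
  \rho_\Phi(x,x',x''):=\frac{|DV(x')|}{|D\Phi(x')|}+\frac{|DV(x'')|}{|D\Phi(x'')|}
    +\sum\frac{|V(\xi)-V(\xi')|}{|\Phi(\xi)-\Phi(\xi')|},
\]
where the sum runs over the three pairs $\{\xi,\xi'\}\subset\{x,x',x''\}$. Define
$\rho_\Psi$ with $\Psi$ in the denominators. We claim that
\begin{equation}
  |k_\Phi-k_\Psi|\LS C\big(\rho_\Phi\hat k_\Phi+\rho_\Psi\hat k_\Psi\big).
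\label{E:KDIFF}
\end{equation}
This is clear if both $\rho_\Phi,\rho_\Psi\GS1/10$. Suppose that $\rho_\Phi<1/10$;
the other case is symmetric. In passing from $\Phi$ to $\Psi$, each of $\zeta$,
$z$, $z-1=(y-y'')/\zeta$, and the two Jacobians changes by a relative amount of
at most $C\rho_\Phi$. Then \eqref{E:KDIFF} follows from the mean value theorem
and the bound on $\nabla E$.

We conclude that $|a_\Phi-a_\Psi|\LS C(A_\Phi+A_\Psi)$ as functions of $x$, where
\[
  A_\Phi(y):=\EPS\int_{|\zeta|\LS C}\int|\zeta|^{\beta/K-2}\hat E(z)\,
    \rho_\Phi(y,\,y-\zeta z,\,y-\zeta z+\zeta)\,dz\,d\zeta
\]
in the coordinate defined by $\Phi$, and likewise for $\Psi$. For fixed
$\zeta,z$, the function $\rho_\Phi$ in this integral is a sum of translates of
$|DV|/|D\Phi|$ and of difference quotients of $V\circ\Phi^{-1}$, with bounded
shifts. By Theorem~\ref{T:QC}~(2) and (3), its $L^2(dy)$-norm over
$\Phi(\Omega_n)$, taken modulo the period, is at most
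$C\|DV\|_{L^2(\Omega_{n+n_0})}$. Minkowski's inequality yields
\[
  \big\||D\Phi|A_\Phi\big\|_{L^2(\Omega_n)}
  +\big\||D\Psi|A_\Psi\big\|_{L^2(\Omega_n)}
    \LS C_\beta\EPS\|DV\|_{L^2(\Omega_{n+n_0})} .
\]
Now (4) follows from the pointwise bound
\[
  |W_\Phi-W_\Psi|\LS C_\beta\EPS|DV|
    +C\min\{|D\Phi|,|D\Psi|\}\,|a_\Phi-a_\Psi| .
  \qedhere
\]
\end{proof}

\subsection{Darcy's Law}

Since $g=u+(M-1)q_1$, the closure \eqref{E:CLOSURE} with $W$ as in \eqref{E:AW}
is equivalent to
\begin{equation}
  g=\Gamma(s,a)\,u,
  \qquad
  \Gamma(s,a):=\frac{1+(M-1)\big(F(s)+f(s)a^1\big)}{1-i(M-1)f(s)a^2}.
\label{E:DARCY}
\end{equation}
By Lemma~\ref{L:FLUX}~(1), for small $\EPS$ we have $\Gamma(s,a)\in\G$ and
$|W|\LS C_\beta\EPS|u|$. The velocities of the two fluids are
\[
  u_1=\frac{u}{s+N(1-s)}+(1-s)W,\qquad u_2=\frac{Nu}{s+N(1-s)}-sW .
\]
For small $\EPS$ and $u\neq0$ they satisfy $|u_2-Nu_1|<\frac12(M-1)|u_1|$. Hence
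\begin{equation}
  Z\in\overline\U\quad\text{a.e.,}\qquad Z\in\U\quad\text{a.e.\ in $\{0<s<1\}$.}
\label{E:STRICT}
\end{equation}

Equation \eqref{E:DARCY} is non-linear, because $a$ depends on $\Phi$. The
uniqueness in the next result is essential, since it excludes oscillations of the
velocity in time.

\begin{proposition}\label{P:DARCY}
Let $\EPS$ be small. For every measurable $s\colon\Omega\to[0,1]$ there is exactly
one $\Phi\in\PP$ satisfying \eqref{E:DARCY}. The map $s\mapsto(\Phi,D\Phi,W)$ is
continuous from $L^1_\LOC$ to $\PP\times L^2_\LOC\times L^2_\LOC$.
\end{proposition}

\begin{proof}
\textbf{Step~1.} Suppose that $\Phi_n$ solves \eqref{E:DARCY} for $s_n$, with
$s_n\to s$ and $\Phi_n\to\Phi$. By Lemma~\ref{L:FLUX}~(3), the coefficients
$\gamma_n:=\Gamma(s_n,a_n)$ converge locally in measure to $\gamma:=\Gamma(s,a)$.
Since $D\Phi_n\to D\Phi$ weakly in $L^2_\LOC$, the limit solves \eqref{E:DARCY}.
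Moreover
\[
  \tfrac12|u_n-u|^2\LS\nabla\cdot\big((P_n-P)(u_n-u)\big)
    +\big((\gamma-\gamma_n)u\big)\cdot(u_n-u),
\]
and the right-hand side tends to zero in the sense of distributions. Thus
$D\Phi_n$ and $W_n$ converge strongly in $L^2_\LOC$.

\medskip

\textbf{Step~2.} Assume that $s$ is also $L$-periodic in $x_2$. Let $\tilde a$ be
a continuous field with the same periods and $|\tilde a|\LS C_\beta\EPS$, and put
$\gamma:=\Gamma(s,\tilde a)$. Let $H$ be the space of sums of a doubly periodic
$H^1$-function and a multiple of $x_2$, modulo constants. By the Lax--Milgram
lemma there is a unique $\psi\in-x_1+H$ with
\[
  \int_{(0,1)\times(0,L)}(\gamma\nabla\psi)\cdot\nabla\chi\,dx=0
  \quad\text{for all $\chi\in H$.}
\]
Define $P$ by \eqref{E:BELT}. The choice $\chi=x_2$ shows that $P$ is periodic in
$x_1$. The quasiregular map $\Phi:=(P,\psi)$, normalized by $\Phi(0)=0$, is the
sum of a periodic and a linear map. The determinant of the linear part is the
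mean of $\det D\Phi$, which is positive. Hence $\Phi$ is proper and of degree
one, and so $\Phi\in\PP$.

By Lemma~\ref{L:FLUX}~(1) and (3), the map $\tilde a\mapsto a_\Phi$ is continuous
and compact. Schauder's theorem provides a fixed point, which solves
\eqref{E:DARCY}. For general $s$ we periodize, let $L\to\infty$, and use Step~1.

\medskip

\textbf{Step~3.} Let $\hat P,\hat u,\hat g,\hat W$ be the differences of two
solutions for the same $s$. Then
$\hat g=(1+(M-1)F(s))\hat u+(M-1)f(s)\hat W$, which implies
\[
  |\hat u|^2+|\hat g|^2\LS C\,\hat g\cdot\hat u+C|\hat W|^2 .
\]
Put $X_n:=\int_{\Omega_n}(|\hat u|^2+|\hat g|^2)\,dx$, and let $\chi(x_2)$ be the
piecewise linear cut-off function between $\Omega_n$ and $\Omega_{n+1}$. The
function $\hat P$ is periodic in $x_1$, and the component $\hat u\cdot e_2$ has
zero mean in $x_1$. Poincar\'e's inequality in $x_1$ therefore gives
\[
  \int_\Omega\chi\,\hat g\cdot\hat u\,dx
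    =-\int_\Omega\hat P\,\hat u\cdot\nabla\chi\,dx\LS C(X_{n+1}-X_n).
\]
By Lemma~\ref{L:FLUX}~(4), for small $\EPS$ we get
$X_n\LS C(X_{n+1}-X_n)+\frac12X_{n+n_0+1}$. Hence
$(C+1)X_n\LS(C+\frac12)X_{n+n_0+1}$. Since $X_n$ grows at most linearly, it
vanishes. This proves uniqueness. Continuity follows from Step~1 and the
compactness of $\PP$.
\end{proof}

\begin{remark}\label{R:DARCY}
If $s\in\{0,1\}$ a.e., then \eqref{E:DARCY} is the linear law $g=\mu(s)u$. In this
case Step~3 applies to all velocities that are uniformly locally
square-integrable. The velocity in Definition~\ref{D:WEAK} is therefore
determined by $s$ and $U$.
\end{remark}

\subsection{Global Existence}

For a level $k\in(0,1)$ and a choice of sign, let
\[
  w:=(s-k)_\pm:=\max\{\pm(s-k),0\}.
\]
We define an entropy $\eta$ and an entropy flux $Q$ by
\[
  \eta''=\mathbf{1}_{\{w>0\}}/f,\qquad Q'=\eta'F',\qquad
  \eta(k)=\eta'(k)=Q(k)=0 .
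\]
The functions $\eta$, $Q$, and $f\eta'$ are continuous on $[0,1]$. Entropies that
cancel the mobility in this way are used in \cite{CSV} for the fractional porous
medium equation. We denote by $\eta_*,Q_*$ the sums over both signs for $k=1/2$.

\begin{proposition}\label{P:EXIST}
For every measurable $s_0\colon\Omega\to[0,1]$ there is $Z\in S$ whose fluxes are
given by Proposition~\ref{P:DARCY} for a.e.\ $t$, with the following properties.
\begin{enumerate}
\item For all $k$, both signs, and all $\varphi\in C_c^\infty(\R^2)$, we have
\begin{equation}
  \frac{d}{dt}\int\eta(s)\varphi^2\,dx+\E(\pm w\varphi^2)
    \LS\int\big(Qu+(f\eta'\mp w)W\big)\cdot\nabla\varphi^2\,dx
\label{E:ENTROPY}
\end{equation}
in the sense of distributions on $(0,\infty)$.
\item With $\nu:=\alpha^2/(12K)$, we have $s(\cdot+\xi)-s=O(|\xi|^\nu)$ in
$L^1_\LOC((0,\infty)\times\R^2)$ as $\xi\to0$ in $\R^3$.
\item For a.e.\ $t_0$ we have $Z(t)\to Z(t_0)$ in $L^2_\LOC$ as $t\to t_0$ outside
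a null set.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step~1.} For $L\in\mathbb{N}$ we solve
\[
  \partial_ts+\nabla\cdot\big(F(s)u+f(s)W\big)=L^{-1}\Delta s
\]
for $0<t<L$ on the torus with periods $1$ and $L$. The initial data is the
periodic extension of $s_0|_{\Omega_{L/2}}$. Given $\tilde s$ with values in
$[0,1]$, we compute the flux from $\tilde s$ by Proposition~\ref{P:DARCY}, solve
the linear heat equation, and truncate the solution to $[0,1]$. This map is
continuous and compact in $L^2$, so it has a fixed point. The solution $s$ of the
corresponding heat equation lies in $L^2(H^1)$, with $\partial_ts\in L^2(H^{-1})$.
The flux equals the divergence-free field $u$ where $s>1$, and it vanishes where
$s<0$. Testing with $(s-1)_+$ and $s_-$ shows that $0\LS s\LS1$.

Let $\eta$ be convex with $\eta'$ Lipschitz, and let $G'=f\eta''$. Then
\[
  f(s)W\cdot\nabla\big(\eta'(s)\varphi^2\big)
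    =W\cdot\nabla\big(G(s)\varphi^2\big)+(f\eta'-G)W\cdot\nabla\varphi^2 .
\]
We test the equation with $\eta'(s)\varphi^2$ and use $\nabla\cdot u=0$. We take
$\eta''=\mathbf{1}_{\{w>0\}}/(f+\delta)$ and let $\delta\to0$, so that
$G(s)\to\pm w$ in $L^2(H^1)$. With Lemma~\ref{L:FLUX}~(2) we obtain
\eqref{E:ENTROPY}, with the additional term $L^{-1}\int\eta\Delta\varphi^2\,dx$ on
the right-hand side.

\medskip

\textbf{Step~2.} Fix $t_*>0$ and a ball $B$ of radius one. We add the two
inequalities for $k=1/2$ and use \eqref{E:SPLIT} with $G(s)=s-1/2$. For
$|x'-x''|<1$ we have
\[
  T\,(s'-s'')\GS\EPS|x'-x''|^\beta|s'-s''|^2\GS c\EPS|\zeta|^{1/2}|s'-s''|^2 .
\]
It follows that $\int_0^{t_*}\int_{\Phi_t(B)}e\,dy\,dt$ is bounded uniformly in
$L>t_*$, where
\[
  e(t,y):=\int_{|x-x'|<1}\frac{|s(y)-s(y')|^2}{|y-y'|^{5/2}}\,dy' .
\]
For $\ell<1$, the set $\Phi_t(B_\ell(x))$ has diameter at most $C\ell^{1/K}$, and
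its area is comparable to the square of its diameter. The rescaled form of
\eqref{E:AINF} gives
\[
  \ell^{-2}\int_{B_\ell(x)}|s(x)-s(x')|^2\,dx'
    \LS C\min\{1,\ell^{1/2K}e\}^\alpha .
\]
We integrate over $(0,t_*)\times B$, and use Jensen's inequality and
\eqref{E:AINF} once more. For the spatial mollification $s_\ell$ we obtain
$s-s_\ell=O(\ell^{3\nu})$ in $L^1((0,t_*)\times B)$. By the equation, the
space-time gradient of $s_\ell$ is $O(\ell^{-2})$ in the same space. The choice
$\ell=|\xi|^{1/3}$ gives (2), uniformly in $L$.

A subsequence therefore converges in $L^1_\LOC$, and also in $L^1_\LOC(\R^2)$ for
a.e.\ $t$. By Proposition~\ref{P:DARCY} the fluxes converge in $L^2_\LOC$. The
limit solves \eqref{E:LIN} with data $s_0$, and it belongs to $S$ by
\eqref{E:STRICT}. Property (1) follows from Lemma~\ref{L:FLUX}~(3),
\eqref{E:LOWER}, and Fatou's lemma.

\medskip

\textbf{Step~3.} By \eqref{E:ENTROPY} and \eqref{E:LOWER}, the function
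$t\mapsto\int\eta_*(s)\varphi^2\,dx$ agrees a.e.\ with the sum of a monotone and a
linear function. Off a null set, it is thus continuous at a.e.\ $t_0$. Since $s$
is weak* continuous in time and $\eta_*''\GS4$, we get $s(t)\to s(t_0)$ strongly.
Proposition~\ref{P:DARCY} then gives (3).
\end{proof}

\subsection{A Priori Bounds}\label{SS:APB}

Let $Z$ be the solution of Proposition~\ref{P:EXIST}. We fix $\sigma\in(0,1)$ and
consider only levels with $|k-\sigma|\LS f(\sigma)/2$. For these we have
\begin{equation}
  c_\sigma w^2\LS\eta\LS C_\sigma w^2,\qquad |Q|+|f\eta'\mp w|\LS C_\sigma w^2 .
\label{E:QUAD}
\end{equation}

To a ball $B_r(x_0)$ we associate an \emph{intrinsic time} $\tau$ by
\begin{equation}
  d\tau:=f(\sigma)\,r^{-2-\beta}d(t)\,dt,
  \qquad d(t):=|\Phi_t(x_0+re_1)-\Phi_t(x_0)| .
\label{E:TIME}
\end{equation}
This change of time is bi-Lipschitz, by \eqref{E:HOLDER}. In this subsection we
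use the time $\tau$, we rescale $B_r(x_0)$ to $B_1$, and we replace $\Phi_t$ by
\[
  \big(\Phi_t(x_0+r\,\cdot)-\Phi_t(x_0)\big)/d(t)\in\NN,
\]
which we again call $\Phi$. It still solves \eqref{E:BELT}. We assume that $r$ is
small in terms of $M,\beta,\sigma$. Since $a$ is uniformly H\"older continuous in
space, there is then $\delta_1>0$, depending only on $M$, such that
\begin{equation}
  \big|\Gamma(s,a)-\Gamma(\sigma,a|_{x=0})\big|\LS\delta_0
  \quad\text{in $B_1\cap\{|s-\sigma|\LS\delta_1\}$.}
\label{E:CLOSE}
\end{equation}
For a time interval $I$ we measure the size of $w$, including its tail, by
\[
  \TAIL{w}:=\sum_{n\GS0}2^{-n/K}\ESUP_{I\times B_{2^n}}w .
\]
The constants in the next two lemmas do not depend on $\beta,\EPS,\sigma$.

\begin{lemma}\label{L:CACC}
Suppose that $\OSC_{I\times B_1}s\LS\Theta\EPS r^{2\beta}$ with $\Theta\GS1$. Let
$w=(s-k)_\pm$ and $\bar w:=(s-k)_\mp$. Let $\varphi\in C_c^\infty(B_{3/4};[0,1])$
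satisfy $|\nabla\varphi|\LS\Lambda$ with $\Lambda\GS1$. Then on $I$
\begin{multline}
  \frac{d}{d\tau}\int f(\sigma)\eta\,\varphi^2\,dx
  +\frac c\Theta\bigg(\|w\varphi\|^2_{L^{4/(1+b)}(dy)}
    +\int w\varphi^2\,dy\int_{\Phi(B_1)}\bar w\,dy\bigg)
\\
  \LS C\Lambda^2\TAIL{w}^2\,\big|\Phi(\{w\varphi>0\})\big|^{1/2+2b}.
\label{E:CACC}
\end{multline}
\end{lemma}

\begin{proof}
Let $A:=\{w\varphi>0\}$. We rescale \eqref{E:ENTROPY} and divide by
$r^{-\beta}d(t)$. The first term becomes the first term in \eqref{E:CACC}. By
\eqref{E:QUAD}, the right-hand side is at most
\[
  C_\sigma r^\beta\Lambda\TAIL{w}^2\int_A|D\Phi|\,dx
  \LS C\Lambda\TAIL{w}^2\int_{\Phi(A)}|D\Phi^{-1}|\,dy
  \LS C\Lambda\TAIL{w}^2|\Phi(A)|^{1-1/p_0},
\]
since $r$ is small. This is of the required form, by \eqref{E:EXPO}.

The term $\E(\pm w\varphi^2)$ becomes
$\frac12\iint\pm(s-s')\big(w\varphi^2-w'(\varphi')^2\big)\KK\,dy\,dy'$, where
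\[
  \KK:=\frac{\mathbf{1}_{\{r|x-x'|<1\}}}{|x-x'|^\beta|y-y'|^3}
    \min\bigg\{1,\frac{\EPS r^{2\beta}|x-x'|^{2\beta}}{|s-s'|}\bigg\}.
\]
We use \eqref{E:HOLDER}, $K\beta\LS b$, and Theorem~\ref{T:QC}~(3) to obtain
\begin{alignat*}{2}
  c\,\Theta^{-1}|y-y'|^{b-3}\LS\KK&\LS C|y-y'|^{-b-3}
    &\quad&\text{for $x,x'\in B_1$,}
\\
  \KK&\LS C|y'|^{-3}&&\text{for $x\in B_{3/4}$, $x'\notin B_1$.}
\end{alignat*}
As in \cite{CCV}, we write $\pm(s-k)=w-\bar w$ and get
\begin{multline*}
  \pm(s-s')\big(w\varphi^2-w'(\varphi')^2\big)
\\
  =(w\varphi-w'\varphi')^2+\big(\bar w'w\varphi^2+\bar w\,w'(\varphi')^2\big)
    -ww'(\varphi-\varphi')^2 .
\end{multline*}

The function $w\varphi$ vanishes on $\Phi(B_1\setminus B_{3/4})$, which has
measure at least $c$. Up to the factor $c/\Theta$, the first term therefore
controls $\|w\varphi\|_{L^2(dy)}^2$, and then the square of the
$H^{(1-b)/2}(\R^2)$-norm in $y$. Sobolev's inequality gives the
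$L^{4/(1+b)}$-norm in \eqref{E:CACC}. The second term gives the product of
integrals.

The third term vanishes unless $x$ or $x'$ belongs to $A$. The integral of
$|y'|^{-3}$ outside $\Phi(B_{2^n})$ is at most $C2^{-n/K}$. Hence the third term
contributes at most $C\TAIL{w}^2\int_{\Phi(A)}(1+H)\,dy$, with
\[
  H(y):=\int_{|\zeta|\LS C}|\varphi(y+\zeta)-\varphi(y)|^{1+2b}|\zeta|^{-3-b}\,d\zeta .
\]
By Minkowski's inequality and \eqref{E:HOLDER}, we have
\[
  \|H\|_{L^{p_0/(1+2b)}(dy)}\LS C\|\nabla_y\varphi\|_{L^{p_0}(dy)}^{1+2b}
  \LS C\Lambda^2 .
\]
We conclude with H\"older's inequality and \eqref{E:EXPO}.
\end{proof}

\begin{lemma}\label{L:DG}
There is $n_1$, depending only on $M$, with the following property. Let $w$ be
one of the functions $(s-k)_\pm$, or a sum $(s-k_+)_++(s-k_-)_-$ with $k_-<k_+$.
Let $I=(\tau_0,\tau_1)$, $h>0$, $\Theta\GS1$, and $0<\vartheta\LS1$. Suppose that
on $I\times B_1$
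\begin{enumerate}[label=(\roman*)]
\item $\OSC s\LS\Theta\EPS r^{2\beta}$ and $\TAIL{w}\LS\Theta h$;
\item for all levels $k'$ within distance $h$ of those in $w$, we have
\[
  |k'-\sigma|\LS f(\sigma)/2,\qquad
  \Theta^{-1}(s-k')_\pm^2\LS f(\sigma)\eta\LS\Theta(s-k')_\pm^2;
\]
\item $|s-\sigma|\LS\delta_1$ wherever $w\LS h$.
\end{enumerate}
If $\int_I|\{w>0\}\cap B_{1/2}|^{\alpha/2}\,d\tau\LS(\vartheta/2\Theta)^{n_1}$,
then $w\LS h$ a.e.\ in $(\tau_0+\vartheta,\tau_1)\times B_{1/4}$.
\end{lemma}

\begin{proof}
Let $R_n:=\frac14(1+2^{-n})$, $h_n:=(1-2^{-n})h$, and
$I_n:=(\tau_0+(1-2^{-n})\vartheta,\tau_1)$. Put
\[
  A_n(\tau):=\{w>h_n\}\cap B_{R_n},\qquad
  X_n:=\int_{I_n}\Big(|A_n|+|\Phi(A_n)|^{1/2+2b}\Big)\,d\tau .
\]
We apply Lemma~\ref{L:CACC} to the one or two truncations that make up
$(w-h_n)_+$. We use a cut-off function between $B_{R_{n+1}}$ and $B_{R_n}$, and we
integrate against a cut-off function in time between $I_{n+1}$ and $I_n$. Since
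$w-h_n\GS2^{-n-1}h$ on $A_{n+1}$, we get
\[
  \ESUP_{I_{n+1}}|A_{n+1}|+\int_{I_{n+1}}|\Phi(A_{n+1})|^{(1+b)/2}\,d\tau
    \LS C^{n+1}\Theta^4\vartheta^{-1}X_n .
\]
By (iii) and \eqref{E:CLOSE}, Lemma~\ref{L:AREA} applies to
$A_{n+1}\subset B_{R_{n+1}}$. It yields
$|A_{n+2}|\LS C^{n+1}|\Phi(A_{n+1})|^{7/8}$. Since $1/2+2b<7/8$, we find with
\eqref{E:AINF} that
\begin{align*}
  X_{n+2}&\LS C^{n+1}\int_{I_{n+1}}|\Phi(A_{n+1})|^{1/2+2b}\,d\tau
\\
  &\LS C^{n+1}\int_{I_{n+1}}|\Phi(A_{n+1})|^{(1+b)/2}|A_{n+1}|^{\alpha b}\,d\tau
  \LS C^{n+1}\big(\Theta^4\vartheta^{-1}X_n\big)^{1+\alpha b}.
\end{align*}
Moreover $X_0\LS C\int_I|A_0|^{\alpha/2}\,d\tau$, again by \eqref{E:AINF}. If
$n_1$ is large, then the superlinear recursion implies that $X_{2n}\to0$.
\end{proof}

\subsection{Partial Regularity}

We call a function \emph{essentially continuous} at a point if its essential
oscillation on small balls around this point tends to zero.

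\begin{proposition}\label{P:REG}
If $\beta$ is small enough, depending only on $M$, then the solution $Z$ of
Proposition~\ref{P:EXIST} is essentially continuous at a.e.\ point of
$\{0<s<1\}$.
\end{proposition}

\begin{proof}
Almost every $(t_0,x_0)$ with $\sigma:=s(t_0,x_0)\in(0,1)$ has the following
properties. It is an $L^2$-Lebesgue point of $D\Phi$, with $D\Phi(t_0,x_0)\neq0$.
The time $t_0$ is as in Proposition~\ref{P:EXIST}~(3). Finally, by
Proposition~\ref{P:EXIST}~(2) and Fatou's lemma, we have
\begin{equation}
  r^{-3}\int_{t_0-r}^{t_0+r}\int_{B_r(x_0)}|s-\sigma|\,dx\,dt\LS r^{\nu/2}
\label{E:RATE}
\end{equation}
along a sequence $r\to0$. We fix such a point. The radius $r$ is taken from this
sequence, and is small in terms of all other quantities.

\medskip

\textbf{Step~1.} We claim that, with $h:=\EPS r^{4\beta}/4$,
\begin{equation}
  |s-\sigma|\LS2h\quad\text{a.e.\ in $(t_0-r/2,t_0+r)\times B_{r/4}(x_0)$.}
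\label{E:SUP}
\end{equation}
Consider the intrinsic time of $B_r(x_0)$. By \eqref{E:COMP}, the quantity
$(d(t)/r)^2$ is comparable to the mean of $|D\Phi_t|^2$ over $B_r(x_0)$. Its
average over $I:=(t_0-r,t_0+r)$ is therefore bounded as $r\to0$. For the same
reason, the intervals $(t_0-r,t_0-r/2)$ and $(t_0-r/2,t_0-r/4)$ have intrinsic
length of order $r^{-\beta}$, which is large.

We apply Lemma~\ref{L:DG} with $k_\pm:=\sigma\pm h$, $\vartheta:=1$, and
$\Theta:=C/h$. Conditions (i)--(iii) hold for small $r$, because $0\LS s\LS1$ and
because of \eqref{E:QUAD}. The inequalities of Cauchy--Schwarz, Jensen, and
Chebyshev, together with \eqref{E:RATE}, give
\[
  \int_I|\{w>0\}\cap B_{1/2}|^{\alpha/2}\,d\tau
    =O\big(r^{-\beta}(r^{\nu/2-4\beta})^{\alpha/2}\big).
\]
If $\beta(1+2\alpha+4n_1)<\alpha\nu/4$, then this is less than $(2\Theta)^{-n_1}$
for small $r$. This proves \eqref{E:SUP}.

\medskip

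\textbf{Step~2.} Fix $x_1\in B_{r/8}(x_0)$ and $t_1\in(t_0-r/4,t_0+r)$. Let
$\tau_\rho$ be the intrinsic time of $B_\rho(x_1)$, and let
$2\rho'\LS\rho\LS r/8$. Because of \eqref{E:SUP} and \eqref{E:CLOSE}, we can apply
Lemma~\ref{L:AREA} on the ball $B_\rho(x_1)$, with $A$ corresponding to
$B_{\rho'}(x_1)$. With \eqref{E:COMP}, it shows that the ratio of the lengths
$d(t)$ for the radii $\rho'$ and $\rho$ is at least $c(\rho'/\rho)^{8/7}$. Hence
\begin{equation}
  d\tau_{\rho'}\GS c\,(\rho/\rho')^{6/7}\,d\tau_\rho
  \quad\text{on $(t_0-r/2,t_0+r)$.}
\label{E:CLOCK}
\end{equation}
Fix $\theta\LS1/4$ with $c\,\theta^{-6/7}\GS2$, and define
\[
  r_j:=\theta^jr^2,\qquad \omega_j:=\EPS r_j^{2\beta}
  \quad\text{for $j\GS0$.}
\]
Let $\vartheta\in(0,1]$ and $\lambda\in(0,1/20]$ be constants depending only on
$M$, to be chosen in Step~3. Let $I_j$ be the interval with right endpoint $t_1$
and $\tau_{r_j}$-length $\vartheta$. The intrinsic times of $B_{r/8}(x_1)$ and
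$B_r(x_0)$ are comparable, so Step~1 and \eqref{E:CLOCK} give
$I_0\subset(t_0-r/2,t_1)$. By the choice of $\theta$, the interval $I_{j+1}$ lies
in the second half of $I_j$, measured in $\tau_{r_j}$.

We claim that there are nested intervals $[l_j,l_j+\omega_j]$ such that
\begin{equation}
  l_j\LS s\LS l_j+\omega_j\quad\text{a.e.\ in $I_j\times B_{r_j}(x_1)$.}
\label{E:OSC}
\end{equation}
For $j=0$ this is \eqref{E:SUP}, since $\omega_0=4h$. Assume that it holds up to
the index $j$, and rescale $B_{r_j}(x_1)$ as in Section~\ref{SS:APB}. Let
$w=(s-k)_\pm$ with $k\in[l_j,l_j+\omega_j]$, and let $w_{\max}$ be the maximum of
this function of $s$ over $[l_j,l_j+\omega_j]$. If $2^nr_j\LS r/8$, then the
induction hypothesis and \eqref{E:SUP} imply
\[
  w\LS w_{\max}+\big((2^n/\theta)^{2\beta}-1\big)\omega_j
  \quad\text{on $I_j\times B_{2^n}$.}
\]
The remaining $n$ contribute at most $C(r_j/r)^{1/K}\LS Cr_j^{1/2K}$ to
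$\TAIL{w}$. Since $2\beta<1/(2K)$, this is less than $\lambda\omega_j$ for small
$r$. We require $\beta$ to be so small that
\begin{equation}
  \sum_{n\GS0}2^{-n/K}\big((2^n/\theta)^{2\beta}-1\big)\LS\lambda,
  \qquad \theta^{2\beta}\GS1-\lambda/4 .
\label{E:BETA}
\end{equation}
Then we have
\begin{equation}
  \TAIL{w}\LS C(w_{\max}+\lambda\omega_j).
\label{E:TAIL}
\end{equation}
Lemma~\ref{L:CACC} applies with $\Theta=1$. For small $r$ we also have
\begin{equation}
  0.49\,w^2\LS f(\sigma)\eta\LS0.51\,w^2\quad\text{on $I_j\times B_1$.}
\label{E:HALF}
\end{equation}

\medskip

\textbf{Step~3.} Put $z:=(s-l_j)/\omega_j$. Fix a cut-off function
$\varphi\in C_c^\infty(B_{3/4};[0,1])$ that equals one on $B_{1/2}$, and a generic
time $\tau_0$ in the first quarter of $I_j$. Since $z^2+(1-z)^2\LS1$ on $B_1$, one
of $\int z^2\varphi^2\,dx$ and $\int(1-z)^2\varphi^2\,dx$ is at most
$\frac12\int\varphi^2\,dx$ at time $\tau_0$. We consider the first case; the
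second one is symmetric.

We use \eqref{E:CACC} for $w=(s-l_j)_+$, together with \eqref{E:TAIL} and
\eqref{E:HALF}. For a.e.\ $\tau>\tau_0$ in $I_j$ we obtain
\[
  \int z^2\varphi^2\,dx\LS(0.53+C\vartheta)\int\varphi^2\,dx
  \LS0.6\int\varphi^2\,dx,
\]
where the last inequality fixes $\vartheta$. At these times the set
$\{z\LS0.9\}\cap B_1$ has measure at least $c$. By \eqref{E:AINF}, the same is
true for its image under $\Phi$.

Next we use \eqref{E:CACC} for $w=\omega_j(z-1+\lambda)_+$. Then
$\TAIL{w}\LS C\lambda\omega_j$ and $\int_{\Phi(B_1)}\bar w\,dy\GS c\,\omega_j$.
Integrating in time, we find that
$\int_{\tau>\tau_0}\int w\varphi^2\,dy\,d\tau\LS C\lambda^2\omega_j$. For
$A:=\{z>1-\lambda/2\}\cap B_{1/2}$ it follows that
\[
  \int_{\tau>\tau_0}|\Phi(A)|\,d\tau\LS C\lambda,
  \quad\text{and so}\quad
  \int_{\tau>\tau_0}|A|^{\alpha/2}\,d\tau\LS C\lambda^{\alpha^2/2}.
\]

Finally, we apply Lemma~\ref{L:DG} to $w=\omega_j(z-1+\lambda/2)_+$, with height
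$\lambda\omega_j/4$ and waiting time $\vartheta/4$. By \eqref{E:SUP},
\eqref{E:TAIL}, and \eqref{E:HALF}, conditions (i)--(iii) hold with a constant
$\Theta$ that does not depend on $\lambda$. The smallness condition therefore
holds for small $\lambda$, which fixes $\lambda$. Only now do we choose $\beta$,
subject to Step~1 and \eqref{E:BETA}. We obtain $z\LS1-\lambda/4$ on $B_{1/4}$
during the second half of $I_j$. Since $\omega_{j+1}\GS(1-\lambda/4)\omega_j$,
this proves \eqref{E:OSC} for $j+1$, with $l_{j+1}:=l_j$.

\medskip

\textbf{Step~4.} For fixed $j$ the length of $I_j$ is bounded below, uniformly in
$(t_1,x_1)$. We use \eqref{E:OSC} for a countable dense set of points $(t_1,x_1)$.
It follows that $s(t)$ is bounded in $C^{2\beta}(B_{r/16}(x_0))$, uniformly for
a.e.\ $t$ near $t_0$. The coefficient $\Gamma(s,a)$ is then uniformly H\"older
continuous in this ball. By the interior Schauder estimate for
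$\nabla\cdot(\Gamma\nabla\psi)=0$, so is $Z(t)$ in a smaller ball. In this ball
the convergence in Proposition~\ref{P:EXIST}~(3) is therefore uniform, and $Z$ is
essentially continuous at $(t_0,x_0)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Minimal Defect}\label{S:MD}

We now write $\bar Z=(\bar s,\bar q_1,\bar q_2)$ for the solution of
Propositions~\ref{P:EXIST} and \ref{P:REG}. The \emph{mixing zone}
$O\subset(0,\infty)\times\Omega$ is the open set of points near which $\bar s$ is
essentially bounded away from $0$ and $1$. By Proposition~\ref{P:REG}, it agrees
with $\{0<\bar s<1\}$ up to a null set. Almost everywhere in $O$, the map $\bar Z$
is essentially continuous and takes values in $\U$; see \eqref{E:STRICT}.

Fix an open space-time ball $\BB$ of radius less than $1/2$, with closure in $O$.
For $\phi,\chi\in C_c^\infty(\BB)$ we define $Z'=(s',q_1',q_2')$ by
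\begin{equation}
  s':=\Delta\phi,\qquad
  Mq_1'+q_2':=-(M-1)\nabla\partial_t\phi,\qquad
  q_1'+q_2':=(\nabla\chi)^\perp .
\label{E:POT}
\end{equation}
Then $Z'$ solves the homogeneous version of \eqref{E:LIN}. Let $S_\BB\subset S$ be
the set of all $\bar Z+Z'$ that take values in $\U$ a.e.\ in $\BB$. Let $X$ be
the closure of the set of their first components in the weak topology of
$L^2(\BB)$. Then $X$ is a \emph{compact metrizable space}. On $X$ we consider the
local defect
\[
  D_\BB(s):=\int_\BB f(s)\,dx\,dt,
\]
which is upper semicontinuous because $f$ is concave. We lower it with localized
plane waves, as in \cite{DLS,CFG,Sz,Mengual}.

\begin{lemma}\label{L:STEP}
For every $Z\in S_\BB$ there are $Z_n\in S_\BB$ with $s_n\to s$ weakly and
\[
  \limsup_{n\to\infty}D_\BB(s_n)\LS D_\BB(s)-c\,D_\BB(s)^2 .
\]
\end{lemma}

\begin{proof}
\textbf{Step~1.} Consider a state $Z_*=(\sigma,\sigma u_1,(1-\sigma)u_2)\in\U$.
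Let $u_\sharp$ be a point closest to $u_2$ on the circle with diameter
$[u_1,Mu_1]$, and put $Z_\sharp:=(1,u_1,-u_\sharp)$. For
$|\lambda|\LS f(\sigma)/3$, the state $Z_*+\lambda Z_\sharp$ has the velocities
\[
  u_1\quad\text{and}\quad u_2+\frac{\lambda}{1-\sigma-\lambda}(u_2-u_\sharp).
\]
The fraction has modulus at most $1/2$. These states therefore form a compact
segment in $\U$.

The vectors $Mu_1-u_\sharp$ and $u_1-u_\sharp$ are orthogonal. Hence there are a
unit vector $\xi$ and numbers $c_1,c_2\in\R$ with
\[
  Mu_1-u_\sharp=(M-1)c_1\xi,\qquad u_1-u_\sharp=c_2\xi^\perp .
\]
Let $\kappa$ be $f(\sigma)/3$ times a fixed non-zero cut-off function with values
in $[0,1]$ and support in the unit ball of $\R^3$. In \eqref{E:POT} we take
\[
  \phi:=-m^{-2}\kappa\cos\big(m(\xi\cdot x-c_1t)\big),\qquad
  \chi:=m^{-1}c_2\kappa\sin\big(m(\xi\cdot x-c_1t)\big).
\]
Then $Z'=\kappa\cos(m(\xi\cdot x-c_1t))Z_\sharp+O(1/m)$. For large $m$, the values
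of $Z_*+Z'$ lie in a compact subset of $\U$, and
\[
  \int s'\,dx\,dt=0,\qquad \int|s'|^2\,dx\,dt\GS c\,f(\sigma)^2 .
\]

\medskip

\textbf{Step~2.} At a.e.\ point of $\BB$ the map $Z$ is essentially continuous,
with a limit $Z_*\in\U$. We rescale the wave of Step~1 to a small ball around this
point, which preserves the form \eqref{E:POT}. For all sufficiently small radii,
we have $Z+Z'\in\U$ and $f(s)\LS2f(\sigma)$ a.e.\ in the ball. By Vitali's
theorem, finitely many disjoint balls of this kind, with radii less than $1/n$,
cover $\BB$ up to measure $1/n$. Adding the corresponding waves to $Z$, we obtain
$Z_n\in S_\BB$ with $s_n\to s$ weakly and
\[
  \liminf_{n\to\infty}\|s_n-s\|^2_{L^2(\BB)}\GS c\int_\BB f(s)^2\,dx\,dt
    \GS c\,D_\BB(s)^2 .
\]
It remains to note that $f(s_n)=f(s)+(1-2s)(s_n-s)-(s_n-s)^2$.
\end{proof}

\begin{lemma}\label{L:CHAIN}
There are infinitely many $Z\in S$ that agree with $\bar Z$ outside $\BB$, satisfy
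$s\in\{0,1\}$ a.e.\ in $\BB$, and obey
\begin{equation}
  \int_{\BB_t}\big(|q_1|^2+|q_2|^2\big)\,dx
    \LS C\int_{\BB_t}\big(|\bar q_1|^2+|\bar q_2|^2\big)\,dx
  \quad\text{for a.e.\ $t$.}
\label{E:SLICE}
\end{equation}
Here $\BB_t$ is the section of $\BB$ at time $t$.
\end{lemma}

\begin{proof}
\textbf{Step~1.} Let $V\subset X$ be non-empty and relatively open. Let $D_0$ be
the infimum of $D_\BB(s)$ over all $Z\in S_\BB$ with $s\in V$. By
Lemma~\ref{L:STEP} we have $D_0\LS D_0-cD_0^2$, so that $D_0=0$. The sets
$\{D_\BB<1/n\}$ are open. We can therefore choose inductively a chain of closed
sets with non-empty interior,
\[
  V\supset V_1\supset V_2\supset\cdots,
  \quad\text{with $D_\BB<1/n$ on $V_n$.}
\]
Since $X$ is compact, the chain has non-empty intersection, and there the defect
vanishes. Thus $\{D_\BB=0\}$ is dense in $X$. If this set were finite, then it
would be all of $X$. That is impossible, because $D_\BB(\bar s)>0$.

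\medskip

\textbf{Step~2.} Let $s\in X$ with $D_\BB(s)=0$, and choose $Z_n\in S_\BB$ with
$s_n\to s$ weakly. Since $|s_n-s|=(1-2s)(s_n-s)$ in $\BB$, the convergence is
strong. By \eqref{E:POT} we have
$\int_{\BB_t}(u_n-\bar u)\cdot(g_n-\bar g)\,dx=0$. Together with \eqref{E:HULL}
this gives
\[
  \int_{\BB_t}\big(|q_{1,n}|^2+|q_{2,n}|^2\big)\,dx
  \LS\int_{\BB_t}u_n\cdot g_n\,dx
  \LS\int_{\BB_t}(\bar u\cdot g_n+u_n\cdot\bar g)\,dx,
\]
so \eqref{E:SLICE} holds for $Z_n$. A subsequence converges weakly to a solution
$Z$ of \eqref{E:LIN} that satisfies \eqref{E:SLICE}. By \eqref{E:HULL} we have
\[
  (1-s)|q_{1,n}|+s|q_{2,n}|\LS M|s_n-s||u_n|\longrightarrow0
  \quad\text{in $L^1(\BB)$.}
\]
Hence $q_1=su$ and $q_2=(1-s)u$ in $\BB$, and so $Z\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
By Vitali's theorem, the set $O$ is the union of a null set and at most countably
many disjoint balls $\BB$ as above. In each of them we replace $\bar Z$ by one of
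the maps of Lemma~\ref{L:CHAIN}. By \eqref{E:SLICE}, the sum of the modifications
converges in $L^2_\LOC([0,\infty)\times\Omega)$, and the bound \eqref{E:ULOC} is
preserved. The result is a relaxed solution with data $s_0$ and $s\in\{0,1\}$
a.e.

This solution has zero defect, so it precedes every element of $S$. Consequently,
an element of $S$ is minimal if and only if its defect vanishes for a.e.\ $t$.
Such elements are weak solutions. The reduction to \eqref{E:NORMAL} then gives
the statement for general parameters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MANY}]
If $U=U_*$, then $v_0=U_*e_2$ and \eqref{E:STABLE} holds. We may therefore assume
\eqref{E:NORMAL}. The distribution $\nabla\cdot(s_0v_0)$ is not non-positive.
Mollifying it with a kernel that is a square, we find
$\varphi\in C_c^\infty(\R^2)$ such that
\[
  J:=\int s_0v_0\cdot\nabla\varphi^2\,dx<0 .
\]

Suppose that $O$ does not meet $(0,t_*)\times\Omega$. Then $\bar s\in\{0,1\}$
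a.e.\ in this set. We have $\eta_*(0)=\eta_*(1)$. Moreover
\[
  c_*:=Q_*(1)-Q_*(0)=\int_0^1\eta_*'F'\,ds>0,
\]
because $\eta_*'$ and $F'$ are strictly increasing and $\eta_*'$ has mean zero. We
add the two inequalities \eqref{E:ENTROPY} for $k=1/2$, and use \eqref{E:LOWER}
and $|W|\LS C_\beta\EPS|u|$. This gives
\[
  c_*\int\bar s\,\bar u\cdot\nabla\varphi^2\,dx\GS-C_{\beta,\varphi}\,\EPS
  \quad\text{for a.e.\ $t\in(0,t_*)$.}
\]
As $t\to0$ we have $\bar s(t)\to s_0$ strongly, and hence $\bar u(t)\to v_0$, by
Proposition~\ref{P:DARCY} and Remark~\ref{R:DARCY}. It follows that
$c_*J\GS-C_{\beta,\varphi}\,\EPS$, which is false for small $\EPS$.

For such $\EPS$, one of the balls in the proof of Theorem~\ref{T:MAIN} can be
chosen inside $(0,t_*)\times\Omega$. In this ball, Lemma~\ref{L:CHAIN} offers
infinitely many choices.
\end{proof}

\section*{Data availability statement}

This work is purely theoretical and involves no data.

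\end{document}
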